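\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\nl}{\mathcal E}
\newcommand{\p}{\mathcal P}
\newcommand{\reg}{\mathcal R}
\newcommand{\ee}{\mathbf e}

\title[The Riesz inequality for convex polygons]{The Riesz Inequality for Convex Polygons with Any Number of Sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, for every $N\geq3$ and every $\alpha\in(0,2)$, the regular $N$-gon is the only maximizer of the interaction energy with kernel $|x-y|^{-\alpha}$ among convex polygons with at most $N$ sides and given area. This proves the conjecture of Bonacini, Cristoferi and Topaloglu for Riesz kernels in the convex class. The same conclusion holds for all positive superpositions of planar Yukawa kernels.
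\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the maximization over polygons of the energy
\[
\nl(E):=\int_E\int_E K(|z-z'|)\dd z\dd z',\qquad E\subset\R^2.
\]
Writing $K_0$ for the modified Bessel function of the second kind, we make the following assumptions on the kernel:
\begin{enumerate}[label=(K\arabic*)]
\item\label{K1} $K(r)=\int_0^\infty K_0(\mu r)\dd m(\mu)$ for a nonzero positive Borel measure $m$ on $(0,\infty)$;
\item\label{K2} $\int_0^1K(r)\,r\dd r<\infty$.
\end{enumerate}
These kernels are smooth, positive and strictly decreasing. They include all the Riesz kernels, because
\[
r^{-\alpha}=\frac{2^{2-\alpha}}{\Gamma(\alpha/2)^2}\int_0^\infty K_0(\mu r)\,\mu^{\alpha-1}\dd\mu,\qquad 0<\alpha<2 .
\]

Among all sets of given area, $\nl$ is maximized by the disk. Bonacini, Cristoferi and Topaloglu \cite[Theorem~1.1]{BCT22} proved by Steiner symmetrization that the equilateral triangle and the square are the unique maximizers among triangles and quadrilaterals. Their result holds for every strictly decreasing $C^1$ kernel $K\geq0$ satisfying \ref{K2}. They left open the case of $N\geq5$ sides, and conjectured that for Riesz kernels the regular $N$-gon is always optimal (see also \cite[Section~4]{BCT24}).

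Bogosel, Bucur and Fragal\`a \cite{BBF24} showed that some restriction on the kernel is necessary: for even $N\geq6$ there are decreasing kernels for which the regular $N$-gon is not a maximizer. They also proved its optimality for $K=-r^2$, for $K=-r^4$, and for characteristic functions of small disks. None of these results applies to a Riesz kernel.

Our main result settles the problem for convex polygons, with no restriction on the number of sides or on the Riesz exponent.

\begin{theorem}\label{thm:main}
Let $K$ satisfy \ref{K1} and \ref{K2}; for instance, let $K(r)=r^{-\alpha}$ with $0<\alpha<2$. Let $N\geq3$, let $\p$ be a convex polygon with at most $N$ sides, and let $\reg_N$ be the regular $N$-gon with the same area. Then
\[
\nl(\p)\leq\nl(\reg_N),
\]
and equality holds only if $\p$ is congruent to $\reg_N$.
\end{theorem}

Since $K_0/2\pi$ is the fundamental solution of $1-\Delta$, the problem reduces to a local one in the whole plane. We cut the plane into at most $2N$ unbounded convex cells, each containing a portion of $\p$ proportional to its opening angle, and impose Neumann conditions on the cuts. We then bound the energy of a cell by an affine function of its opening. This function is a tangent line to the energy $F(\theta)$ of a right triangle in a wedge of angle $\theta$.

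This scheme comes from earlier work. Decompositions with area proportional to angle were used by Solynin and Zalgaller \cite{SZ04} for the logarithmic capacity. The recent proofs of the polygonal Saint-Venant and Faber--Krahn inequalities by Bogosel, Bucur and Fragal\`a \cite{BBF26}, Wang \cite{Wang1,Wang2} and Li \cite{Li} rest on convex cells with mixed boundary conditions and on convexity in the opening angle. In particular, cells defined by weighted distances to the sides, the optimization of a single cell, and concavity along the proportional path all appear in \cite{BBF26}.

In those recent proofs the cells lie inside the polygon. Ours cross its boundary, which is neither a level line of the potential nor the seat of a boundary condition, and the field far from the polygon matters. The two main steps therefore need different arguments. To study $F$, we transplant the field by moving each ray of the wedge rigidly, and we control the error by Hardy inequalities for the angular derivative of the potential. To show that optimal cells are wedges, we slide and tilt their sides in two opposite directions and extend the potential by reflection.

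We do not remove the convexity assumption when $N\geq5$; for a nonconvex polygon a cell could meet several sides. Gaussian kernels, proposed in \cite{BBF24}, do not satisfy \ref{K1} and are not covered either.

\medskip\noindent\textit{Structure of the paper.}
The cells are constructed in Section~\ref{sec:cells}. Section~\ref{sec:wedges} contains the estimates on wedges, and Section~\ref{sec:tangent} the tangent line inequality for $F$. In Section~\ref{sec:proof} we identify the optimal cell and prove Theorem~\ref{thm:main}. Two elementary computations are postponed to the appendices.

\section{Decomposition of the plane into cells}\label{sec:cells}

By \ref{K1} and scaling, it suffices to prove Theorem~\ref{thm:main} for $K=K_0/2\pi$ and an arbitrary area. We fix this kernel and denote the area by $2\pi\tau$. For an open set $V$ and a bounded set $S\subset V$, let
\begin{equation}\label{eq:J}
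J(V,S):=\max_{v\in H^1(V)}\int_V\bigl(2\chi_Sv-v^2-|\nabla v|^2\bigr).
\end{equation}
Then $0\leq J(V,S)\leq|S|$ and $\nl(\p)=J(\R^2,\p)$. If the open sets $V_i$ partition $\R^2$ up to a null set, restricting the maximizer to each of them gives
\begin{equation}\label{eq:decouple}
\nl(\p)\leq\sum_iJ(V_i,V_i\cap\p).
\end{equation}
We write $\ee(\phi):=(\cos\phi,\sin\phi)$ and $\ee^\perp(\phi):=\ee(\phi+\pi/2)$.

\begin{definition}
A \emph{cell} is an unbounded open convex polygonal set $V$, together with a line, written as $\{x=h\}$ in suitable Cartesian coordinates $(x,y)$, such that:
\begin{enumerate}[label=(\roman*)]
\item $S:=V\cap\{x<h\}$ is bounded and nonempty;
\item $V\cap\{x>h\}$ is bounded by the \emph{base} $\Gamma:=V\cap\{x=h\}$ and by a lower and an upper half-line, with directions $\ee(\theta_-)$ and $\ee(\theta_+)$, where $-\frac\pi2<\theta_-<\theta_+<\frac\pi2$.
\end{enumerate}
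The \emph{opening} is $\gamma:=\theta_+-\theta_-$, and we set $J(V):=J(V,S)$. The cell is \emph{balanced} if $|S|=\tau\gamma$. It is \emph{one-sided} if the coordinates can be chosen so that $\theta_-\geq0$. It is a \emph{wedge} if $V$ has only one vertex.
\end{definition}

The maximizer $u$ in \eqref{eq:J} is called the \emph{potential} of the cell. It solves
\[
-\Delta u+u=\chi_S\quad\text{in }V,\qquad \partial_\nu u=0\quad\text{on }\partial V,
\]
so $J(V)=\int_V(|\nabla u|^2+u^2)$ and $0<u<1$ in $V$. Near a convex corner, a Neumann solution with bounded right-hand side is of class $W^{2,s}$ for some $s>2$ \cite[Section~4.4]{Gri}. Away from the corners one can reflect across the sides. Hence $u\in H^2(V)\cap C^{1,\varepsilon}(\overline V)$ for some $\varepsilon>0$, and $\nabla u$ is bounded and vanishes at the vertices of $V$.

\begin{lemma}\label{lem:partition}
Let $\p$ be a convex polygon with $n$ sides and area $2\pi\tau$. Up to a null set, $\R^2$ can be partitioned into at most $2n$ balanced one-sided cells $V$ with $S=V\cap\p$, so that each side of $\p$ consists of one or two bases.
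\end{lemma}

\begin{proof}
We choose weights variationally, as in optimal transport (compare \cite{Oli}). Let $\nu_i$ be the exterior normal to the $i$-th side, and let $d_i$ be the signed distance from its line, positive in $\p$. The function
\[
\Psi(t):=\int_\p\min_i(\log d_i-t_i)-\tau\int_0^{2\pi}\max_i\bigl(\log(\nu_i\cdot\ee(\phi))_+-t_i\bigr)\dd\phi
\]
on $\R^n$ is unchanged if the same constant is added to all the $t_i$. Suppose that $\min t_i=t_j=0$ and $\max t_i=M$. The first integral is at most $C-2\pi\tau M$. The second integrand is at least $\log(\nu_j\cdot\ee)$ on a half-circle, and at least $-C-M$ everywhere. Thus $\Psi(t)\leq C'-\pi\tau M$, and $\Psi$ has a maximum point $t$.

Put $w_i:=\exp t_i$ and
\[
V_i:=\{d_i/w_i<d_j/w_j\text{ for all }j\neq i\},\qquad \mathcal Q:=\{z:\nu_j\cdot z<w_j\text{ for all }j\}.
\]
Let $\gamma_i$ be the angle subtended at the origin by the face of $\mathcal Q$ with normal $\nu_i$. Ties in the minimum and in the maximum occur only on null sets, so $\Psi$ is differentiable, and $\partial_i\Psi=0$ reads $|V_i\cap\p|=\tau\gamma_i$.

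The set $V_i$ contains the relative interior of the $i$-th side, so $\gamma_i>0$. Hence $\mathcal Q$ and $\p$ have the same normals. For $s>0$, the section of $V_i$ by $\{d_i=-sw_i\}$ is therefore the $i$-th side of $\p+s\mathcal Q$. Moreover $V_i\cap\{d_i>0\}=V_i\cap\p$. Thus $V_i$ is a balanced cell with opening $\gamma_i$.

If $V_i$ is not one-sided, then $\theta_-<0<\theta_+$. By convexity, $V_i\cap\p$ lies between the horizontal lines through the endpoints of the base. Some horizontal line crossing the base therefore divides it into parts of areas $\tau\theta_+$ (above) and $\tau|\theta_-|$ (below). This line cuts $V_i$ into two balanced one-sided cells.
\end{proof}

\section{Estimates on wedges}\label{sec:wedges}

Let $(r,\phi)$ be polar coordinates. For $0<\theta<\pi/2$, the balanced \emph{right wedge} is
\[
W_\theta:=\{0<\phi<\theta\},\qquad T_\theta:=W_\theta\cap\{x<h\},\qquad h=h(\theta):=\sqrt{2\tau\theta\cot\theta}.
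\]
We set $F(\theta):=J(W_\theta,T_\theta)$ and $f(\theta):=F(\theta)/\theta$. The potential of $\reg_N$ in $\R^2$ has all the symmetries of $\reg_N$, so
\begin{equation}\label{eq:regular}
\nl(\reg_N)=2NF(\pi/N)=2\pi f(\pi/N).
\end{equation}
The map $(x,y)\mapsto(hx,hy\tan\theta)$ turns \eqref{eq:J} into a coercive quadratic problem on a fixed wedge, with coefficients smooth in $\theta$. Hence $F$ is smooth. For the same reason, the potential of $W_\theta$, transported by these maps to $W_{\theta'}$, attains $F(\theta')$ up to $O(|\theta'-\theta|^2)$.

For the potential $u$ of $W_\theta$ we use the notation
\[
p:=-u_r,\qquad q:=\frac{u_\phi}r,\qquad k:=\frac hx,\qquad \sigma(\phi):=1+\frac{2\phi}{\sin2\phi}.
\]
Comparison with $\exp(h-x)$ and elliptic estimates show that $u$ and its derivatives decay exponentially. Since $|\nabla u|\leq Cr^\varepsilon$, we also have $k\nabla u\in L^2(W_\theta)$.

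\subsection{The direction of the gradient}

Related directional inequalities for Robin problems on right triangles appear in \cite{CC,Wang2}.

\begin{lemma}\label{lem:signs}
In a wedge with $\theta_-\geq0$ the potential satisfies $u_y<0$. In $W_\theta$ we have
\begin{equation}\label{eq:signs}
0<q\leq p\tan\phi .
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma_\pm$ be the two sides, $u_\pm:=\ee(\theta_\pm)\cdot\nabla u$, and $M_\pm:=\max\{0,\sup_{\Sigma_\pm}u_\pm\}$. The Neumann condition gives $u_\pm=u_\mp\cos\gamma$ on $\Sigma_\mp$, where $0<\cos\gamma<1$. Since $\ee(\theta_\pm)$ is tangent to $\Sigma_\pm$, differentiating the equation gives
\[
\int_V(\nabla u_\pm\cdot\nabla\varphi+u_\pm\varphi)=-\cos\theta_\pm\int_\Gamma\varphi
\]
for all $\varphi\in H^1(V)$ vanishing on $\Sigma_\mp$. The choice $\varphi=(u_\pm-M_\mp\cos\gamma)_+$ shows that $M_\pm\leq M_\mp\cos\gamma$. Hence $M_\pm=0$, and $u_y=u_\pm\sin\theta_\pm\leq0$ on $\Sigma_\pm$.

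Now $\Delta u_y=u_y$ in all of $V$, so either $u_y<0$ or $u_y\equiv0$. In the second case the Neumann condition on $\Sigma_+$ would make $u$ constant, which is impossible.

In $W_\theta$ we have $u_\phi\in H^1_0(W_\theta)$ and $(1-\Delta)u_\phi=y\,\mathcal H^1|_\Gamma\geq0$. Thus $q>0$. Finally, $q\cos\phi-p\sin\phi=u_y<0$.
\end{proof}

\subsection{Hardy inequalities for the angular derivative}

\begin{lemma}\label{lem:hardy}
Let $U:=W_\theta\cap\{x>h\}$. For every $\theta\in(0,\pi/2)$,
\begin{equation}\label{eq:H0}
\int_U(\sigma k^2-1)\,q^2\geq0.
\end{equation}
If $\theta\leq\pi/3$ and $\psi:=\pi\phi/(3\theta)$, then also
\begin{gather}
\int_U\Bigl[(1-k)^2-\frac49k^2\Bigr]q^2\leq0,\label{eq:H1}\\
\int_{T_\theta}\Bigl[\Bigl(\frac5{16}+\frac9{(3-\tan^2\psi)^2}\Bigr)(k-1)^2-2(k-1)-1\Bigr]q^2\leq0.\label{eq:H2}
\end{gather}
\end{lemma}

\begin{proof}
The function $\zeta:=u_\phi=rq$ vanishes on $\partial W_\theta$ and solves $\Delta\zeta=\zeta$ off $\Gamma$. Let $w:=(1-k)^2\phi\cot\phi$, which vanishes on $\Gamma$ together with its gradient. Testing the equation with $w\zeta$, and using $|\nabla\zeta|^2\geq\partial_y(\zeta^2/y)$, we get
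\[
\frac12\int_U\zeta^2\Delta w\geq\int_Uw|\nabla\zeta|^2\geq-\int_U\zeta^2\,\frac{w_y}y .
\]
This is \eqref{eq:H0}, because
\[
r^2\Bigl(\frac12\Delta w+\frac{w_y}y\Bigr)=-(1-k)^2+2k(1-k)(\sigma-2)+(3k^2-2k)(\sigma-1)=\sigma k^2-1.
\]

Next let $\eta$ be either $(1-k)_+$ or $(k-1)_+\cos\phi$. As $\eta=0$ on $\Gamma$, testing with $\eta^2\zeta$ gives $\int|\nabla(\eta\zeta)|^2\leq\int|\nabla\eta|^2\zeta^2$. Here the bound $|\zeta|\leq Cr^{1+\varepsilon}$ allows a cutoff at the origin.

The inequality $\int_0^\theta(\varphi')^2\geq\int_0^\theta\mathcal V\varphi^2$ holds on $H^1_0(0,\theta)$ for
\[
\mathcal V=\frac{\pi^2}{\theta^2}\geq9\qquad\text{and for}\qquad
\mathcal V=\frac{\pi^2}{4\theta^2}\Bigl(1+\frac1{\sin^23\psi}\Bigr)\geq\frac94\Bigl(1+\frac1{\sin^23\psi}\Bigr).
\]
Indeed, $\sin(\pi\phi/\theta)$ and its square root are positive solutions of the respective equations $-\varphi''=\mathcal V\varphi$. Applying it to $\eta\zeta$ on each circular arc, we obtain
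\[
\int_{W_\theta}\bigl(\mathcal V\eta^2-r^2|\nabla\eta|^2\bigr)q^2\leq0.
\]

For the first $\eta$ we have $r^2|\nabla\eta|^2=k^2/\cos^2\phi\leq4k^2$ in $U$, and the first $\mathcal V$ gives \eqref{eq:H1}. For the second $\eta$ we have, in $T_\theta$,
\[
r^2|\nabla\eta|^2=1+(k^2-1)\cos^2\phi\leq1+2(k-1)+(k-1)^2\cos^2\phi .
\]
Moreover $\cos^2\phi\geq\cos^2\psi\geq\frac14$ and $\sin3\psi/\cos\psi=\frac12(3-\tan^2\psi)\sin2\psi$. So the second $\mathcal V$ satisfies $(\mathcal V-1)\cos^2\phi\geq\frac5{16}+9(3-\tan^2\psi)^{-2}$, which gives \eqref{eq:H2}.
\end{proof}

\subsection{Transplantation by rigid motions of the rays}

For $0<\lambda<\pi/(2\theta)$, set
\[
g(\phi):=\lambda\tan\lambda\phi-\tan\phi,\qquad
Q(\lambda):=\int_{W_\theta}\bigl[-2kg\,pq+(k^2g^2+\lambda^2-1)q^2\bigr].
\]

\begin{proposition}\label{prop:transplant}
For every $\theta\in(0,\pi/2)$,
\begin{equation}\label{eq:derivative}
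\theta^2f'(\theta)=-2\int_{W_\theta}(k\sigma\tan\phi\;pq-q^2)<0.
\end{equation}
If $\theta\leq\pi/3$ and $0<\lambda<1$, then
\begin{equation}\label{eq:transplant}
F(\lambda\theta)\leq\lambda\bigl(F(\theta)+Q(\lambda)\bigr).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the map.} Let $\lambda\neq1$ and $\rho(\phi):=h/\cos\phi$. Define on $W_\theta$
\[
\Phi(r\ee(\phi)):=c(\phi)+r\ee(\lambda\phi),\qquad c(\phi):=\int_0^\phi\rho(s)g(s)\ee(\lambda s)\dd s .
\]
Then $D\Phi\,\ee(\phi)=\ee(\lambda\phi)$ and $D\Phi\,\ee^\perp(\phi)=kg\,\ee(\lambda\phi)+\lambda\ee^\perp(\lambda\phi)$. Hence
\[
\det D\Phi=\lambda,\qquad |D\Phi\nabla u|^2=(p-kgq)^2+\lambda^2q^2.
\]
The function $g$ has the sign of $\lambda-1$. So for $\phi<\phi'$ there are $a,a'>0$ such that
\begin{equation}\label{eq:caustic}
c(\phi')-c(\phi)=\operatorname{sgn}(\lambda-1)\bigl(a\ee(\lambda\phi)+a'\ee(\lambda\phi')\bigr).
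\end{equation}
This vector cannot equal $r\ee(\lambda\phi)-r'\ee(\lambda\phi')$ with $r,r'>0$, so $\Phi$ is injective. The derivative of $\phi\mapsto\Phi(\rho(\phi)\ee(\phi))$ is $(0,\lambda\rho/\cos\lambda\phi)$. Thus $\Phi$ maps $\Gamma$ into $\{x=h\}$ and preserves the two sides of this line.

Let $W'$ be the wedge of opening $\lambda\theta$ lying above the $x$-axis and below the line $c(\theta)+\R\ee(\lambda\theta)$. Write its vertex as $(h-h',0)$, and let $T':=W'\cap\{x<h\}$.

For $z\in W'$, the function $(z-c(\phi))\cdot\ee^\perp(\lambda\phi)$ is positive at $0$ and negative at $\theta$. At its first zero its derivative $-\lambda(z-c(\phi))\cdot\ee(\lambda\phi)$ is nonpositive. Therefore $\Phi(W_\theta)$ contains $W'$ up to a null set. The remainder $Z:=\Phi(W_\theta)\setminus W'$ is contained in $\Phi(T_\theta)$. With $T_1:=T_{\lambda\theta}$, $h_1:=h(\lambda\theta)$ and $s:=h_1/h'$, we get
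\begin{equation}\label{eq:cusp}
|Z|=|T_1|-|T'|=(1-s^{-2})|T_1|,\qquad s\geq1 .
\end{equation}

Let $v\in C_c^\infty(\R^2)$. The function $v\circ\Phi$ is bounded and its gradient is $O(1/r)$, so it can be used to test the equation for $u$:
\[
\int_{T_\theta}v\circ\Phi=\int_{W_\theta}\bigl[(D\Phi\nabla u)\cdot(\nabla v\circ\Phi)+u\,(v\circ\Phi)\bigr].
\]
Young's inequality and a change of variables give
\begin{equation}\label{eq:dual}
\int_{W'\cup Z}\bigl(2\chi_{\{x<h\}}v-v^2-|\nabla v|^2\bigr)\leq\lambda\bigl(F(\theta)+Q(\lambda)\bigr).
\end{equation}
By density this holds for all $v\in H^1(\R^2)$.

\smallskip\noindent\emph{Step 2: proof of \eqref{eq:derivative}.} The area $|Z|$ is a smooth nonnegative function of $\lambda$ vanishing at $1$. So $|Z|$ and $s-1$ are $O((\lambda-1)^2)$. In \eqref{eq:dual}, take a Lipschitz extension of the function obtained from $u$ by the diagonal affine map of $T_\theta$ onto $T'$. This gives
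\[
F(\lambda\theta)\leq\lambda(F(\theta)+Q(\lambda))+O((\lambda-1)^2)
\]
for $\lambda$ on both sides of $1$. Hence $\theta^2f'(\theta)=Q'(1)$, which is the identity in \eqref{eq:derivative}. By \eqref{eq:signs}, the integral there is at least $\int(k\sigma-1)q^2$. This integrand is positive in $T_\theta$, and its integral over $U$ is nonnegative by \eqref{eq:H0}.

\smallskip\noindent\emph{Step 3: proof of \eqref{eq:transplant}.} Let $\lambda<1$. By \eqref{eq:caustic}, the whole image of $\Phi$ lies below the line $c(\theta)+\R\ee(\lambda\theta)$, and each transported ray crosses the $x$-axis at a negative abscissa. Thus $Z\subset\{x\leq0,\ y\leq0\}$ and $h'\geq h$. Since $\theta\leq\pi/3$, we have
\[
1\leq s\leq h_1/h\leq(3\sqrt3/\pi)^{1/2}<1.3 .
\]

Let $u_1$ be the potential of $W_{\lambda\theta}$, and let $w(x):=1-u_1(x,0)$ for $0\leq x<h_1$. Then $w\geq0$, $w'\geq0$, $w'(0)=0$ and $w''=w+\partial_{yy}u_1$. By Lemma~\ref{lem:signs}, $-w'/x\leq\partial_{yy}u_1\leq0$ on the axis. The upper bound gives $w''\leq w$, whence
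\[
w'\leq xw,\qquad (w')^2\leq G:=w^2-w(0)^2 .
\]
The lower bound now gives $w''\geq0$. So $G$ is convex, with $G(0)=0$.

Put $I:=\int_{W_{\lambda\theta}}(2\chi_{T_1}u_1-u_1^2)$. Since $u_1(x,y)\leq u_1(x,0)\leq1$, Jensen's inequality yields
\[
\frac I{|T_1|}\leq\frac1{|T_1|}\int_{T_1}(1-w(x)^2)\leq1-w(0)^2-G(2h_1/3).
\]

Define $v(x,y):=u_1\bigl(s(x+h'-h)_+,\,sy_+\bigr)$ on $W'\cup Z$; it extends to a function in $H^1(\R^2)$. At a point of $Z$ we have $v=1-w(\xi)$ with $0\leq\xi\leq h_1-sh\leq\frac3{13}h_1$. By convexity, $G(\xi)\leq\frac9{26}G(2h_1/3)$. As $1+s^2<\frac{26}9$, we obtain on $Z$
\[
2v-v^2-|\nabla v|^2\geq1-w(0)^2-(1+s^2)G(\xi)\geq\frac I{|T_1|}.
\]
By \eqref{eq:cusp}, the left-hand side of \eqref{eq:dual} is therefore at least
\[
s^{-2}I-\int_{W_{\lambda\theta}}|\nabla u_1|^2+(1-s^{-2})I=F(\lambda\theta).\qedhere
\]
\end{proof}

\section{The tangent line inequality}\label{sec:tangent}

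In this section we show that $F$ lies below its tangent line at $\pi/N$ for every $N\geq5$. We begin with openings up to $\pi/3$.

\begin{lemma}\label{lem:backward}
If $0<\theta_1\leq\pi/5$ and $\theta_1<\theta\leq\pi/3$, then
\[
F(\theta_1)<F(\theta)+(\theta_1-\theta)F'(\theta).
\]
\end{lemma}

\begin{proof}
Let $\lambda:=\theta_1/\theta$, and define
\begin{equation}\label{eq:AB}
b:=\frac2\lambda-3+\lambda^2=\frac{(1-\lambda)^2(2+\lambda)}\lambda,\qquad
A:=\frac2b\Bigl[\Bigl(\frac1\lambda-1\Bigr)\sigma+g\cot\phi\Bigr],\qquad B:=\frac{g^2}b.
\end{equation}
In Appendix~\ref{app:trig} we verify that, for $0<\phi<\theta$ and $\psi=\pi\phi/(3\theta)$,
\begin{equation}\label{eq:trig}
A\geq2,\qquad A-B\geq\frac53,\qquad B\leq z:=\frac{21}{25}\tan^2\psi .
\end{equation}
By Proposition~\ref{prop:transplant} and \eqref{eq:signs},
\begin{align*}
\frac{F(\theta)+(\theta_1-\theta)F'(\theta)-F(\theta_1)}\lambda
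&\geq-\Bigl(\frac1\lambda-1\Bigr)\theta^2f'(\theta)-Q(\lambda)\\
&=b\int_{W_\theta}\bigl[Ak\tan\phi\;pq-(1+Bk^2)q^2\bigr]\geq b\int_{W_\theta}Pq^2,
\end{align*}
where $P:=Ak-1-Bk^2$. We show that $\int Pq^2$ is positive both over $U$ and over $T_\theta$.

In $U$ we have $0<k<1$, so
\[
P+(1-k)^2-\frac49k^2=(A-2)k+\Bigl(\frac59-B\Bigr)k^2\geq\Bigl(A-B-\frac{13}9\Bigr)k^2>0.
\]
Hence $\int_UPq^2>0$ by \eqref{eq:H1}.

In $T_\theta$ put $t:=k-1>0$ and $z_0:=\frac{63}{25}$, so that $0<z<z_0$. By \eqref{eq:trig}, $P\geq\frac23+(\frac53-z)t-zt^2$. Adding one half of the bracket in \eqref{eq:H2}, we get at least
\begin{equation}\label{eq:quadratic}
\frac16+\Bigl(\frac23-z\Bigr)t+Ct^2,\qquad C:=\frac{z_0^2}{2(z_0-z)^2}-\Bigl(z-\frac5{32}\Bigr).
\end{equation}
The arithmetic-geometric mean inequality gives
\[
(z_0-z)^2\Bigl[z-\frac5{32}+\frac32\Bigl(z-\frac23\Bigr)_+^2\Bigr]
\leq\frac4{27}\Bigl(z_0-\frac5{32}\Bigr)^3+\frac3{32}\Bigl(z_0-\frac23\Bigr)^4<3.07<\frac{z_0^2}2 .
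\]
Thus $C>\frac32(z-\frac23)_+^2$, and \eqref{eq:quadratic} is positive. By \eqref{eq:H2}, $\int_{T_\theta}Pq^2>0$.
\end{proof}

For wider openings we use a comparison of three regular polygons, proved in Appendix~\ref{app:three}.

\begin{lemma}\label{lem:three}
At equal area, $3\nl(\reg_4)\geq\nl(\reg_3)+2\nl(\reg_6)$.
\end{lemma}

\begin{proposition}\label{prop:tangent}
Let $N\geq5$, and let $L_N$ be the affine function tangent to $F$ at $\pi/N$. Then $F\leq L_N$ on $(0,\pi/2)$, with equality only at $\pi/N$. Moreover $L_N(0)>0$.
\end{proposition}

\begin{proof}
The last assertion follows from \eqref{eq:derivative}, as $L_N(0)=-(\pi/N)^2f'(\pi/N)$. On $(0,\pi/N)$ the strict inequality is Lemma~\ref{lem:backward}. The same lemma shows that the quotient $(F(\theta)-F(\pi/N))/(\theta-\pi/N)$ has negative derivative on $(\pi/N,\pi/3]$. So $F<L_N$ there too.

Now let $\pi/3<\theta<\pi/2$. The affine function $L_N-L_5$ is nonpositive at $\pi/N$ and nonnegative at $\pi/5$, so it suffices to treat $N=5$. Write $f_n:=f(\pi/n)$ and $d:=-\frac\pi5f'(\frac\pi5)>0$. Then
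\[
\frac{L_5(\theta)}\theta=f_5-d\Bigl(1-\frac\pi{5\theta}\Bigr).
\]
The inequality $F(\pi/4)\leq L_5(\pi/4)$ gives $d\leq5(f_5-f_4)$. Since $f$ is decreasing, Lemma~\ref{lem:three} and \eqref{eq:regular} yield
\[
\frac{L_5(\theta)}\theta>f_5-\frac35d\geq3f_4-2f_5>3f_4-2f_6\geq f_3>f(\theta).\qedhere
\]
\end{proof}

\section{Maximality of regular polygons by sliding and tilting}\label{sec:proof}

We now extend Proposition~\ref{prop:tangent} from right wedges to all one-sided cells.

\begin{proposition}\label{prop:cell}
Let $N\geq5$. Every balanced one-sided cell with opening $\gamma$ satisfies $J(V)\leq L_N(\gamma)$. Equality holds only if $(V,S)$ is congruent to $(W_{\pi/N},T_{\pi/N})$.
\end{proposition}

\begin{proof}
Fix $n\geq2$, and let $M$ be the supremum of $J(V)-L_N(\gamma)$ over the balanced one-sided cells $V$ with at most $n$ sides. Then $M\geq0$. We show that $M$ is attained and that every maximizer is a right wedge. The claim then follows from Proposition~\ref{prop:tangent}.

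\smallskip\noindent\emph{Step 1: existence of a maximizer.} If $M=0$, then $W_{\pi/N}$ is one. Otherwise take a maximizing sequence with $J(V)-L_N(\gamma)\geq M/2$. Since $L_N\geq0$ and $J(V)\leq\tau\gamma$, both $J(V)$ and $\gamma$ stay away from zero.

The set $S$ lies in a strip of width $\delta\leq2|S|/\operatorname{diam}S$. One of the directions $\ee(\theta_\pm)$ makes an angle at least $\gamma/2$ with this strip. Lines in that direction meet $V$ in half-lines, and on a half-line $\sup v^2\leq\int(v^2+(v')^2)$. Hence
\[
\int_Sv^2\leq\frac\delta{\sin(\gamma/2)}\|v\|_{H^1(V)}^2,\qquad J(V)\leq\frac{|S|\,\delta}{\sin(\gamma/2)} .
\]
So $\operatorname{diam}S$ is bounded. By convexity, $2|S|(\tan\theta_+-\tan\theta_-)\leq|\Gamma|^2$. Therefore $|\Gamma|$ stays away from zero and $\theta_+$ stays away from $\pi/2$.

After translations, a subsequence converges to a cell of the same class. The potentials take values in $[0,1]$ and converge weakly in $H^1_{\rm loc}$ of the limit cell along a further subsequence. By semicontinuity, the limit cell is a maximizer.

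From now on $V$ is any maximizer and $u$ is its potential. Any one-sided cell $V'$ with at most $n$ sides becomes balanced after a dilation. Consequently, for all $v\in H^1(V')$,
\begin{equation}\label{eq:max}
\mathcal J(V',v):=\frac{\tau\gamma'}{|S'|}\int_{V'}(2\chi_{S'}v-v^2)-\int_{V'}|\nabla v|^2-L_N(\gamma')\leq M=\mathcal J(V,u).
\end{equation}

\smallskip\noindent\emph{Step 2: the endpoints of $\Gamma$ are not vertices of $V$.} Otherwise an unbounded side $\Sigma$ starts at such an endpoint. Slide it inwards by a distance $t$, and call the new cell $V_t$. The opening is unchanged and $|S|$ changes by $O(t^2)$. Thus
\[
\mathcal J(V_t,u)=M+t\int_\Sigma(u^2+|\nabla u|^2)+o(t).
\]
The integral is positive by Hopf's lemma, contradicting \eqref{eq:max}. So all vertices lie in $\{x<h\}$.

\smallskip\noindent\emph{Step 3: $V$ is a wedge.} Suppose that $V$ has $l\geq2$ vertices, and let $\Sigma_0,\dots,\Sigma_l$ be its sides, with exterior normals $\nu_j$. An affine function $a_j$ on $\Sigma_j$ determines an infinitesimal rigid motion $X_j$ equal to $a_j\nu_j$ on $\Sigma_j$. It is either a normal translation or a rotation about a point of the line of $\Sigma_j$. Move each of these lines by the flow of $X_j$ for a time $t$, keeping $\{x=h\}$ fixed, and call the resulting cell $V_t$. Its opening $\gamma_t$ is an affine function of $t$.

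At a vertex $Y$, consider the quadratic form
\[
q_Y(\xi):=\sum_j(\xi\cdot\nu_j)(\xi\cdot\mathbf t_j).
\]
The sum is over the two sides meeting at $Y$, and $\mathbf t_j$ is the unit tangent to $\Sigma_j$ pointing towards $Y$. This form has zero trace, so it vanishes on some line through the origin. We impose the following linear conditions on $(a_j)$:
\begin{enumerate}[label=(\alph*)]
\item the initial velocity $\xi_Y$ of each vertex $Y$ belongs to a fixed line on which $q_Y=0$;
\item on an unbounded side, $a_j$ is constant if the side is horizontal, and otherwise $a_j$ vanishes at the endpoint of $\Gamma$ on that side;
\item the derivative of $\tau\gamma_t-|S_t|$ vanishes at $t=0$.
\end{enumerate}
These are $l+3$ conditions on $2l+2>l+3$ parameters, so there is a nonzero solution. By (b), $V_t$ is one-sided for small $t$ of either sign.

Let $\kappa:=|S|^{-1}\int_V(2\chi_Su-u^2)$ and $\Lambda[v]:=(2v-\kappa)\chi_{\{x<h\}}-v^2-|\nabla v|^2$. For the test functions $v_t\to u$ used below, (c) gives
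\begin{equation}\label{eq:lagr}
\mathcal J(V_t,v_t)=\int_{V_t}\Lambda[v_t]+\kappa\tau\gamma_t-L_N(\gamma_t)+o(t^2).
\end{equation}

Let $t>0$ be small. Fix a large $R$, so that outside the disks $B_{Rt}(Y)$ the regions swept by different sides are disjoint. Using a cutoff, change $u$ in each $B_{2Rt}(Y)$ so that it equals $u(Y)$ in $B_{Rt}(Y)$. Since $u\in C^1(\overline V)$ and $\nabla u(Y)=0$, this changes $\int_V\Lambda$ by $o(t^2)$. Extend the new function to $V_t\cup V_{-t}$, by these constants in the disks $B_{Rt}(Y)$ and by even reflection across the sides elsewhere. Call the result $u_t$.

Consider $\omega:=\chi_{V_t}+\chi_{V_{-t}}-2\chi_V$. Outside the disks, in the region swept by $\Sigma_j$, the function $\omega$ is odd under reflection across $\Sigma_j$, while $\Lambda[u_t]$ is even. For the factor $\chi_{\{x<h\}}$, evenness follows from (b). So these regions contribute nothing to $\int\omega\Lambda[u_t]$.

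In $B_{Rt}(Y)$ the function $\Lambda[u_t]$ is constant, and
\[
\int_{B_{Rt}(Y)}\omega=q_Y(\xi_Y)\,t^2+o(t^2)=o(t^2).
\]
Indeed, up to an area $o(t^2)$ the corner is translated by $\pm t\xi_Y$. The signed region swept by each adjacent side then consists of a half-strip, whose area in the disk is odd in $t$, and a right triangle of signed area $\frac12t^2(\xi_Y\cdot\nu_j)(\xi_Y\cdot\mathbf t_j)$. From \eqref{eq:lagr} we conclude that
\[
\mathcal J(V_t,u_t)+\mathcal J(V_{-t},u_t)=2M+o(t^2).
\]

Choose $j$ with $a_j\not\equiv0$. Let $\varphi\in C_c^\infty(\R^2)$ be supported near a relatively interior point of $\Sigma_j\cap\{x<h\}$. Using the equation for $u$, we get
\[
\mathcal J(V_t,u_t+t\varphi)+\mathcal J(V_{-t},u_t-t\varphi)=2M+t^2\bigl(4\mathcal B(\varphi)-2\|\varphi\|_{H^1(V)}^2\bigr)+o(t^2),
\]
where $\mathcal B(\varphi):=\int_{\Sigma_j}a_j\bigl((1-u)\varphi-\nabla u\cdot\nabla\varphi\bigr)$. We may multiply $\varphi$ by any real number, so \eqref{eq:max} forces $\mathcal B(\varphi)=0$.

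Let $s$ and $\nu$ be tangential and normal coordinates along $\Sigma_j$. We have shown that $a_j(1-u)+(a_ju_s)_s=0$ on a segment. By the equation for $u$, this says that
\[
\partial_\nu(X_j\cdot\nabla u)=a_ju_{\nu\nu}-a_j'u_s=0 .
\]
Also $X_j\cdot\nabla u=0$ on $\Sigma_j$, and $(1-\Delta)(X_j\cdot\nabla u)=0$ in $S$. By unique continuation, $X_j\cdot\nabla u=0$ in $S$.

Thus in $S$ the analytic function $u$ depends locally only on the distance from a point, or only on one linear coordinate. It is not constant, since $u<1$. In the first case the Neumann condition forces the lines of all sides to pass through that point, contradicting $l\geq2$. In the second case it forces every side to be parallel or perpendicular to $X_j$, contradicting $0<\gamma<\pi/2$. Hence $l=1$.

\smallskip\noindent\emph{Step 4: $\theta_-=0$.} Suppose that $\theta_->0$. Tilt the base about its midpoint $(h,y_0)$ by a small angle $t$, keeping $V$ and $u$ fixed. The cell remains one-sided and $|S|$ changes by $O(t^2)$. So \eqref{eq:max} gives $\int_\Gamma u\,(y-y_0)=0$. This is impossible, because $u_y<0$ by Lemma~\ref{lem:signs}. Hence $V$ is a right wedge.
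\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $N=3,4$ the result follows from \cite[Theorem~1.1]{BCT22}, since $\nl(\reg_3)<\nl(\reg_4)$ by \eqref{eq:regular} and \eqref{eq:derivative}.

Let $N\geq5$, and let $V_1,\dots,V_l$, with $l\leq2N$, be the cells given by Lemma~\ref{lem:partition}. They are balanced, so their openings $\gamma_i$ add up to $2\pi$. By \eqref{eq:decouple}, Proposition~\ref{prop:cell} and $L_N(0)>0$,
\[
\nl(\p)\leq\sum_{i=1}^lL_N(\gamma_i)=2NL_N(\pi/N)-(2N-l)L_N(0)\leq\nl(\reg_N).
\]
If equality holds, then $l=2N$ and each cell is congruent to $W_{\pi/N}$. Thus $\p$ is an $N$-gon with the same area and perimeter as $\reg_N$. It is regular, by the equality case of the classical isoperimetric inequality for polygons.

After scaling, this proves the theorem for each kernel $K_0(\mu r)$. Integrating with respect to $m$ gives the general case, including strictness, since the energies are finite by \ref{K2}.
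\end{proof}

\appendix

\section{The trigonometric estimates}\label{app:trig}

\begin{proof}[Proof of \eqref{eq:trig}]
We use the expansion $\tan\phi=\sum_{j\geq1}2\phi/(c_j^2-\phi^2)$, where $c_j=(j-\frac12)\pi$. Put $w_j:=2\phi\cot\phi/(c_j^2-\phi^2)$ and $t_j:=\phi^2/c_j^2$. Then $\sum w_j=1$ and
\[
-g\cot\phi=(1-\lambda^2)M,\qquad M:=\sum_j\frac{w_j}{1-\lambda^2t_j},\qquad \frac\sigma2=\sum_j\frac{w_j}{1-t_j}.
\]
Since $\lambda\phi\leq\pi/5$, we have $1\leq M\leq\frac{25}{21}$. Chebyshev's inequality for similarly ordered sequences gives
\[
\frac\sigma2-M=(1-\lambda^2)\sum_j\frac{w_jt_j}{(1-t_j)(1-\lambda^2t_j)}\geq(1-\lambda^2)\Bigl(\frac\sigma2-1\Bigr)M.
\]
Set
\[
\beta:=\frac{1+\lambda}{2+\lambda}\leq\frac23,\qquad G:=2\sigma-4=\frac{4\phi}{\sin2\phi}-2\geq0,\qquad H:=\lambda(1+\lambda)\tan^2\phi .
\]
From \eqref{eq:AB} we obtain
\[
A=2M+\frac{4(\sigma/2-M)}{(1-\lambda)(2+\lambda)}\geq M(2+\beta G)\geq2,\qquad B=\beta M^2H .
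\]

By convexity, $\tan\phi\leq\frac{3\theta}\pi\tan\psi$. The quantity $\theta^2\beta\lambda(1+\lambda)=\theta_1(\theta+\theta_1)^2/(2\theta+\theta_1)$ increases in both $\theta$ and $\theta_1$, so it is at most $\frac{64}{975}\pi^2$. Therefore
\[
B\leq\Bigl(\frac{25}{21}\Bigr)^2\frac{576}{975}\tan^2\psi\leq\frac{21}{25}\tan^2\psi .
\]

Finally, $A-B\geq M\bigl(2-\beta(MH-G)\bigr)$, and the right-hand side is concave in $M$. It is at least $\frac53$ at both $M=1$ and $M=\frac{25}{21}$, provided that
\begin{equation}\label{eq:HG}
H\leq G+\frac12,\qquad\frac{25}{21}H\leq G+\frac9{10}.
\end{equation}

If $\phi\leq\pi/5$, put $t:=\tan\phi$, so that $t^2<0.53$. Then $H\leq2t^2$, and the alternating series
\[
G=2\Bigl(t+\frac1t\Bigr)\arctan t-2=\frac43t^2-\frac4{15}t^4+\dots
\]
gives $G\geq\frac{16}{15}t^2$. Both inequalities in \eqref{eq:HG} follow.

If $\pi/5\leq\phi\leq\pi/3$, then $H\leq H_*:=\frac\pi5(\phi+\frac\pi5)\tan^2\phi/\phi^2$. The functions $H_*$ and $G$ are convex, because their Taylor coefficients are nonnegative. We bound $G$ from below by a tangent line on each of two intervals:
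\[
\begin{array}{c|c|c|c}
\text{interval}&\text{point of tangency}&\text{tangent at the endpoints}&H_*\text{ at the endpoints}\\\hline
{[\pi/5,\pi/4]}&\pi/5&>0.64,\quad>1.03&<1.06,\quad1.44\\
{[\pi/4,\pi/3]}&7\pi/24&>0.98,\quad>2.60&1.44,\quad2.88
\end{array}
\]
With $H_*$ in place of $H$ and the tangent in place of $G$, \eqref{eq:HG} holds at the endpoints. By convexity it holds throughout.
\end{proof}

\section{The triangle, the square and the hexagon}\label{app:three}

\begin{proof}[Proof of Lemma~\ref{lem:three}]
We use only that $K$ is decreasing, so we may normalize the area to $1$. Let $C_n(r)$ be the mean over $\omega$ of $|\reg_n\cap(\reg_n+r\ee(\omega))|$. This area is the integral of $(\text{chord length}-r)_+$ over the chords parallel to $\ee(\omega)$, so $C_n$ is convex and nonincreasing. Moreover
\[
\nl(\reg_n)=2\pi\int_0^\infty K(r)C_n(r)\,r\dd r,\qquad 2\pi\int_0^\infty C_n(r)\,r\dd r=1.
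\]
It is therefore enough to find $r_0>0$ such that $\Theta:=3C_4-C_3-2C_6$ is nonnegative on $(0,r_0)$ and nonpositive on $(r_0,\infty)$. Indeed, then $\int K\Theta\,r\dd r=\int(K-K(r_0))\Theta\,r\dd r\geq0$.

Let $\langle\cdot\rangle$ denote the mean over $\omega\in(0,\pi/6)$. The triangle has height $H=3^{1/4}$, and it meets each translate in a homothetic triangle. The hexagon has width $w=(4/3)^{1/4}$, and it meets each translate in a parallelogram, possibly with two corners removed. With $a:=\frac rw\cos\omega$ and $b:=\frac rw\cos(\frac\pi3-\omega)$, this gives
\begin{align*}
C_3(r)&=\bigl\langle(1-r\cos\omega/H)_+^2\bigr\rangle,\\
C_4(r)&=\frac2\pi\int_0^{\pi/2}(1-r\cos\omega)_+(1-r\sin\omega)_+\dd\omega,\\
C_6(r)&=\bigl\langle\tfrac43(1-a)_+(1-b)-\tfrac13(1-2b)_+^2\bigr\rangle .
\end{align*}
In particular,
\begin{align*}
C_3(r)&=1-\frac{6r}{\pi H}+\Bigl(\frac1{2\sqrt3}+\frac3{4\pi}\Bigr)r^2&&(r\leq H),\\
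C_4(r)&=1-\frac{4r}\pi+\frac{r^2}\pi&&(r\leq1),\\
C_4(r)&=\frac2\pi\Bigl(\frac\pi2-2\arccos\frac1r+2\sqrt{r^2-1}-1-\frac{r^2}2\Bigr)&&(1\leq r\leq\sqrt2),\\
C_6(r)&=1-\frac{4r}{\pi w}+\Bigl(\frac3{2\pi}-\frac1{2\sqrt3}\Bigr)r^2+\frac13\bigl\langle(2b-1)_+^2\bigr\rangle&&(r\leq w).
\end{align*}
We have $\pi\Theta'(0)=6/H+8/w-12=0.0038\ldots>0$, and $(2b-1)_+/r$ is nondecreasing in $r$. Hence $\Theta/r^2$ is decreasing on $(0,1]$ and positive near $0$. It remains to prove that $D:=3C_4-C_3\leq2C_6$ for $r\geq1$.

\smallskip\noindent\emph{Case $1\leq r\leq5/4$.} On $(1,\sqrt2)$,
\[
C_4''(r)=\frac2\pi\Bigl(\frac2{r^2\sqrt{r^2-1}}-1\Bigr).
\]
So $3C_4''>1.3>C_3''$ on $(1,5/4]$, and $D$ is convex there. The formulas above give
\[
D(1)<0.06,\qquad D(1.1)<0.002,\qquad D(1.12)<0,\qquad D(1.25)<0 .
\]
Thus $D<0$ on $[1.12,1.25]$.

Since $C_6(w)=0.0126\ldots$ and $C_6'(w)=-0.4057\ldots$, the tangent to $2C_6$ at $w$ exceeds $0.08$ at $r=1$ and $0.004$ at $r=1.1$. Hence $D\leq2C_6$ on $[1,1.1]$.

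For $r=1.12$ and $2\pi/15\leq\omega\leq\pi/6$ we have $1-a>0.047$, $1-b>0.097$ and $b>\frac12$. On $[1.1,1.12]$ it follows that
\[
2C_6\geq2C_6(1.12)\geq\tfrac8{15}\cdot0.047\cdot0.097>0.002>D .
\]

\smallskip\noindent\emph{Case $r\geq5/4$.} We may assume $r<\sqrt2$, since otherwise $C_4=0$. Let $s:=2H/\sqrt3>\sqrt2$. From $\cos\omega\leq\frac{\sqrt3}2+\frac12(\frac\pi6-\omega)$ we get
\[
C_3(r)\geq\frac6\pi\int_0^{\pi/6}\Bigl(1-\frac rs-\frac t{\sqrt2H}\Bigr)_+^2\dd t=\frac{2\sqrt2H}\pi\Bigl(1-\frac rs\Bigr)^3=:\underline C(r).
\]
The ratio $\underline C(r)/(\sqrt2-r)^3$ is increasing. On the other hand, $C_4''$ is convex, and $C_4$, $C_4'$, $C_4''$ vanish at $\sqrt2$. Hence $C_4(r)/(\sqrt2-r)^3$ is nonincreasing. Since
\[
3C_4(5/4)<0.005<0.006<\underline C(5/4),
\]
we conclude that $D\leq0$ in this range as well.
\end{proof}

\end{document}
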